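\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\hol}{\mathcal{O}}
\newcommand{\sD}{\mathcal{D}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\sL}{\mathcal{L}}
\newcommand{\sN}{\mathcal{N}}
\newcommand{\sU}{\mathcal{U}}
\newcommand{\sV}{\mathcal{V}}
\newcommand{\sW}{\mathcal{W}}
\newcommand{\ra}{\rightarrow}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Sym}{Sym}

\title{The golden ratio and surfaces with $p_g=q=2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
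We classify the minimal surfaces of general type with $p_g=q=2$ and $K^2\geq 7$ which have an involution with regular quotient. They are isogenous to a product, or belong to the known family with $K^2=7$ and Albanese map of degree $3$, or belong to a new family.

The new surfaces have $K^2=8$ and are quadruple covers of Abelian surfaces with real multiplication by the golden ratio. They form an irreducible connected component of dimension $2$ of the moduli space, and their universal cover is not the bidisk.
\end{abstract}

\maketitle

\section*{Introduction.}

Why should the golden ratio enter the classification of algebraic surfaces?

There are two reasons. If two curves of genus $2$ on an Abelian surface have intersection number $3$, they differ by an endomorphism $\varphi$ with $\varphi^2=\varphi+1$. And the standard representation of $\mathfrak S_4$ is induced from a subgroup of index $3$.

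Let $S$ be a minimal complex surface of general type with $p_g=q=2$, so that $4\leq K^2\leq 9$, and let $d$ be the degree of its Albanese map. The case $K^2=4$ is settled in \cite{CMP}. Du, Jiang and Zhang \cite{DJZ} settled the cases $K^2=5,6$. Their list includes the surfaces of Alessandro and Catanese \cite{AC}, whose existence was proved by Catanese and Sernesi \cite{CS}.

For $K^2\geq 7$ the known examples, listed in \cite{AC}, are:
\begin{itemize}
\item the surfaces isogenous to a product, classified by Penegini \cite{Pe};
\item the PP7 surfaces $\Sym^2(\tilde C)/(\ZZ/3)$, where $\ZZ/3$ acts freely on a curve $\tilde C$ of genus $4$, which have $K^2=7$, $d=3$ \cite{CF,PP};
\item Rito's surfaces with $K^2=7$, $d=2$ \cite{Ri};
\item two rigid surfaces with $K^2=8$, $d=2$, not covered by the bidisk, found by Polizzi, Rito and Roulleau \cite{PRR}, who classified the surfaces with these invariants.
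\end{itemize}

Here is a further example. Let $C$ be a smooth curve of genus $2$ whose Jacobian $A$ has a Rosati invariant endomorphism $\varphi$ with $\varphi^2=\varphi+1$. Let $\eta\in\Pic^0(C)$ have order $2$. Then
$$\pi: C\times C\ra A,\qquad \pi(x,y)=x+\varphi(y)$$
is a triple cover, and $\eta\boxtimes\eta$ has trivial norm. The trigonal construction of Recillas \cite{Re} (see Casnati \cite{Cas} for higher dimension) turns these data into a quadruple cover $S(C,\varphi,\eta)\ra A$. We call it a {\bf golden surface}.

Say that $S$ is {\bf symmetric} if it has an involution acting as $-1$ on $H^0(\Omega^1_S)$, that is, an involution with regular quotient. Our main result makes no assumption on $d$, on the Albanese surface, or on the branch curve.

\begin{thm}\label{main1}
Let $S$ be a symmetric minimal surface of general type with $p_g=q=2$ and $K^2\geq 7$. Then exactly one of the following holds:
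\begin{itemize}
\item[(i)] $K^2=8$ and $S$ is isogenous to a product;
\item[(ii)] $K^2=7$, $d=3$ and $S$ is a PP7 surface;
\item[(iii)] $K^2=8$, $d=4$ and $S$ is a golden surface.
\end{itemize}
\end{thm}

This theorem controls the limits of golden surfaces, and leads to the second result.

\begin{thm}\label{main2}
Every golden surface is smooth, has ample canonical divisor and $p_g=q=2$, $K^2=8$, and its Albanese map is finite of degree $4$. Its universal cover is not the bidisk. The golden surfaces form an irreducible connected component of dimension $2$ of the moduli space of surfaces of general type.
\end{thm}

The idea of the classification is that the involution puts a quadratic form of rank at most $4$ on the twisted cohomology of $S$. The two rulings of the corresponding quadric produce two curves in the Albanese surface, from which $S$ can be reconstructed. This is suggested by the Tannakian theory of convolution of Kr\"amer and Weissauer \cite{KW}. Kr\"amer lifts to covers of Tannaka groups at the level of characteristic cycles in \cite{K2}, and studies generic ranks of convolutions in \cite{K1}. We need actual $\sD$-modules, and obtain them using Schnell's results \cite{Sch}.

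We do not classify the surfaces which are not symmetric. By Theorem \ref{main1}, these include the surfaces of \cite{Ri} and the two rigid surfaces of \cite{PRR}.

\section{Notation}

1) For an Abelian surface $A$ we put $\hat A=\Pic^0(A)$. We write $\phi_D:A\ra\hat A$ for the map associated to a divisor $D$, and $[N]$ for multiplication by $N$. ``Almost all'' means all but finitely many.

A surface is isogenous to a product if it has a finite \'etale cover which is a product of curves of genus $\geq 2$. This condition is open and closed in moduli \cite{Ca}.

\medskip

2) A {\bf module} is a holonomic $\sD_A$-module $K$, and $\rk K$ is its generic rank. It is called {\bf flat} if it is a vector bundle with integrable connection. The simple module supported at $x$ is $\delta_x$. The convolution $K*K'$ is the direct image of $K\boxtimes K'$ under the sum map.

Let $A^\natural$ be the moduli space of flat line bundles on $A$. For $\kappa\in A^\natural$, let $H^j(K,\kappa)$, $-2\leq j\leq 2$, be the de Rham cohomology of $K\otimes\kappa$, and let $\chi(K)$ be its Euler characteristic. We use three known facts.
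\begin{itemize}
\item[(F1)] \cite{La,Ro} The Fourier--Mukai transform is an equivalence between the bounded coherent derived categories of $\sD_A$ and $\hol_{A^\natural}$. The derived fibre at $\kappa$ of the transform of $K$ is $H^*(K,\kappa)$. Convolution corresponds to tensor product, $[N]_*$ to $[N]^*$, and flat modules to complexes with finite support.
\item[(F2)] \cite{Sch} For general $\kappa$ we have $H^j(K,\kappa)=0$ if $j\neq0$, and $H^{\pm2}(K,\kappa)=0$ for almost all $\kappa$. A simple module with $\chi=0$ is flat, or is a twist of the pull-back of a module with $\chi>0$ on an elliptic curve. In the latter case $H^1$ and $H^{-1}$ are nonzero for infinitely many $\kappa$.
\item[(F3)] \cite{Mo} The decomposition theorem and the hard Lefschetz theorem hold for semisimple modules.
\end{itemize}
In particular, two complexes whose transforms agree outside a finite set are isomorphic modulo flat modules.

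\medskip

3) Consider the triples $(P,\lambda,\nabla)$ with $P\in\hat A$, where $\nabla$ is a $\lambda$-connection: $\nabla(fs)=f\nabla s+\lambda\, df\otimes s$. They form a vector bundle of rank $3$ on $\hat A$. Its projectivization is
$$p:\overline A=A^\natural\sqcup\Delta\ra\hat A,\qquad \Delta=\{\lambda=0\}=\hat A\times\PP(H^0(\Omega^1_A)).$$
The map $[N]$ extends to an \'etale self-map of $\overline A$, with group $\hat A[N]$.

Let $\sU$ be a reflexive sheaf on $\overline A$, locally free along $\Delta$, and let $\sU_\omega$ be its restriction to $\hat A\times\{\omega\}$. Let $K$ be the inverse transform of $\sU|_{A^\natural}$. As a complex of $\hol_A$-modules, $K$ is the inverse Mukai transform of $\bigcup_k p_*\sU(k\Delta)$. Vector fields act on it through functions with a simple pole along $\Delta$ \cite{La}.

Hence the order of pole filters $K$. The graded complex has coherent cohomology over ${\rm gr}\,\sD_A$, and in large degrees it is given by the relative inverse Mukai transform of $\sU|_\Delta$. So the projectivized characteristic varieties of the cohomology modules of $K$ lie in
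\begin{equation}\label{char}
\{(x,\omega)\ |\ H^*(\hat A,\sU_\omega\otimes P_x^{-1})\neq0\},
\end{equation}
where $P_x\in\Pic^0(\hat A)$ corresponds to $x\in A$. If this set has dimension $\leq1$, then $K$ is holonomic.

\section{Geometry of the golden triple cover, and the trigonal construction.}

Let $(C,\varphi,\eta)$ be as in the Introduction. Embed $C$ in $A$ by means of a Weierstrass point, and identify $\hat A$ with $A$ through $\phi_C$.

\begin{lemma}\label{norm}
The map $\pi$ is finite of degree $3$. For $\eta_1,\eta_2\in A[2]$ we have $\Nm_\pi(\eta_1\boxtimes\eta_2)=\varphi(\eta_1+\eta_2)$.
\end{lemma}

\begin{proof}
The endomorphism $\varphi$ is invertible, and $\phi_{\varphi(C)}=\varphi^{-2}=2-\varphi$ has trace $3$ on the tangent space. So $\deg\pi=C\cdot\varphi(C)=3$. No curve is contracted, because $\varphi(C)$ is not a translate of $C$.

The map $\pi$ sends $\{x\}\times C$ isomorphically to $x+\varphi(C)$, and $C\times\{y\}$ to $C+\varphi(y)$. Thus the norm is $\varphi^{-2}\eta_1+\varphi\eta_2$. Finally $\varphi^3=2\varphi+1$ is the identity on $A[2]$.
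\end{proof}

View $\xi=\eta\boxtimes\eta$ as a local system with monodromy $\pm1$. Outside the branch curve, a fibre of $\pi_*\xi$ is a sum of three lines, with generators $e_1,e_2,e_3$ defined up to sign. The eight vectors $\pm e_1\pm e_2\pm e_3$ are the vertices of two opposite tetrahedra.

A loop exchanges the tetrahedra exactly when it acts by $-1$ on $\Nm_\pi\xi$. By Lemma \ref{norm} this never happens. So the vertices of one tetrahedron form an \'etale cover of degree $4$ of the complement of the branch curve. We define
$$a:S=S(C,\varphi,\eta)\ra A$$
as the normalization of $A$ in this cover.

\begin{prop}\label{golden}
The surface $S$ is smooth, connected and symmetric, with $p_g=q=2$, $K_S^2=8$ and $K_S$ ample. Its Albanese map is $a$.
\end{prop}

\begin{proof}
Since $\pi$ is finite, each point of $A$ has a connected neighbourhood $U$ such that $\xi$ is trivial on $\pi^{-1}(U)$. Choose a trivialization for which $v=e_1+e_2+e_3$ is a vertex of our tetrahedron. The other vertices are the $2e_i-v$, and they correspond to the three points of the fibre of $\pi$. By normality,
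\begin{equation}\label{local}
a^{-1}(U)\cong U\sqcup\pi^{-1}(U).
\end{equation}
Hence $S$ is smooth.

A section $f$ of $\pi_*\xi$ defines a function on $S$, by scalar product with the vertices. In terms of \eqref{local} this function is $({\rm tr} f,\ 2f-{\rm tr} f)$. Therefore
$$a_*\CC_S=\CC_A\oplus\pi_*\xi,\qquad a_*\hol_S=\hol_A\oplus\pi_*(\xi\otimes\hol_{C\times C}).$$
By the K\"unneth formula, $S$ is connected, $p_g=q=2$ and $e(S)=4$. Noether's formula gives $K_S^2=8$. Since $a$ is finite, $S$ has no rational curves, so $K_S$ is ample.

Suppose that $0\neq\gamma\in\hat A$ becomes trivial on $S$. Then $\xi\cong\pi^*\gamma^{-1}$, and restriction to $C\times\{0\}$ shows that $\gamma$ has order $2$. But then $\Nm_\pi\xi=\gamma^{-3}$ is nontrivial, a contradiction. Thus $a$ is the Albanese map.

Finally, the involution $(-1,-1)$ of $C\times C$ preserves $\xi$ and has fixed points. So it lifts to an involution of $\xi$, which acts on the eight vertices. After changing its sign if necessary, it preserves each tetrahedron. We obtain an involution of $S$ lying over $-1_A$.
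\end{proof}

\section{The Albanese map of a symmetric surface and its factorization.}

In this section and the next, $S$ is as in Theorem \ref{main1} and is {\em not} isogenous to a product. Let $\iota$ be the involution, and normalize the Albanese map $a:S\ra A$ so that $a\circ\iota=-a$. For $\alpha\in\hat A$ put $k_\alpha=h^1(K_S+a^*\alpha)$. Note that $k_\alpha=k_{-\alpha}$.

\subsection{The local system of the Albanese map.}
The first two lemmas are essentially contained in \cite{CH} and \cite[\S\S3--4]{DJZ}.

\begin{lemma}\label{finite}
The map $a$ is surjective, and $k_\alpha=0$ for almost all $\alpha$.
\end{lemma}

\begin{proof}
Otherwise, by \cite{B2}, $S$ is fibred over a curve of genus $2$, or over an elliptic curve with at least two multiple fibres. Let $g$ be the genus of the fibre. Recall that a fibration over a curve of genus $b$ has $\chi(\hol)\geq(g-1)(b-1)$, with equality only for \'etale bundles \cite{B1}.

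In the first case equality holds. In the second case the multiplicities $m_i$ divide $g-1$, so $g\geq3$. An \'etale cover of $S$, of some degree $k$, is then fibred over a curve with $2b-2=k\sum(1-1/m_i)\geq k$. This cover has $\chi(\hol)=k$, so equality holds again. In both cases $S$ would be isogenous to a product.
\end{proof}

Write $a_*\CC=\CC\oplus\VV$ on the open set over which $a$ is finite and \'etale, and put $r=\rk\VV=d-1$. Let $G\subset\mathfrak S_d$ be the monodromy group. Let $B$ be the direct image of the ramification divisor.

\begin{lemma}\label{irr}
The local system $\VV$ is irreducible, so $G$ is $2$-transitive. No nontrivial translate of $\VV$ is isomorphic to $\VV$. Moreover
$$B^2=8(r+\ell),\qquad \ell:=\sum_{\alpha\neq0}\binom{k_\alpha+1}{2}.$$
\end{lemma}

\begin{proof}
We have $a_*\omega_S=\hol_A\oplus\sF$, where $\sF$ is the sheaf of locally square integrable holomorphic $2$-forms with values in $\VV$. Now $\chi(\sF)=1$, all the groups $H^2(\sF\otimes\alpha)$ vanish, and almost all the groups $H^1(\sF\otimes\alpha)$ vanish. So the Mukai transform of the derived dual of $\sF$ is a shift of a torsion free sheaf of rank one, $L\otimes I_Z$ (see \cite[\S4]{DJZ}).

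This sheaf is indecomposable, and it is not isomorphic to its twist by any $P_x$ with $x\neq0$. The assertions on $\VV$ follow.

Since $q=2$, we have $0\notin Z$. By the linearity theorem of \cite{GL}, near $\alpha\neq0$ the ideal $I_Z$ is presented by a $k_\alpha\times(k_\alpha+1)$ matrix of linear forms. It therefore equals $\mathfrak m_\alpha^{k_\alpha}$, and $Z$ has length $\ell$.

The Mukai transform exchanges rank and Euler characteristic, and preserves $c_1^2$. Hence $r=L^2/2-\ell$ and $L^2=c_1(\sF)^2$. By Riemann--Roch, $c_1(\sF)=B/2$.
\end{proof}

Let $\Gamma_1,\dots,\Gamma_c$ be the irreducible curves contracted by $a$. By the decomposition theorem, the direct image of the $\sD$-module $\hol_S$ is
\begin{equation}\label{dec}
\hol_A\oplus M\oplus\bigoplus_{i=1}^c\delta_{a(\Gamma_i)},
\end{equation}
where $M$ is the simple module extending $\VV$. By Lemma \ref{irr}, $[N]_*M$ is simple for every $N$. Put
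$$n=\chi(M)=e(S)-c=12-K^2-c.$$

\begin{lemma}
We have $2\leq n\leq4$.
\end{lemma}

\begin{proof}
For a general unitary $\kappa$, the group $H^2(S,a^*\kappa)$ has dimension $e(S)$ and $h^{2,0}=h^{0,2}=1$. The curves $\Gamma_i$ give independent classes of type $(1,1)$ in it. So $n\geq2$.

It remains to show that $c>0$ when $K^2=7$. Suppose that $\iota$ has only isolated fixed points. Their number is congruent to $e(S)=5$ modulo $2$, but it is divisible by $4$ by the holomorphic Lefschetz formula. So $\iota$ fixes a curve, and $a$ maps this curve into $A[2]$.
\end{proof}

By Simpson \cite{Si}, the cohomology jump loci for flat line bundles and for Higgs line bundles on $S$ correspond to each other. They are finite unions of torsion translates of subtori coming from quotients of $A$. Lemma \ref{finite} therefore gives:

\medskip
\noindent $(*)$ {\em The complex $(\Omega_S^\bullet\otimes a^*P,\nabla)$ has hypercohomology only in degree $2$ at all points of $\overline A$, except for finitely many torsion points of $A^\natural$.}

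\subsection{The rank of the exterior square.}
Call a module $K$ {\bf good} if it is simple, not flat, and $H^{\pm1}(K,\kappa)=0$ for almost all $\kappa$. For such a module $H^{\pm 2}(K,\kappa)$ always vanishes, and by (F3) we may put
$$h_\kappa(K)=\dim H^{-1}(K,\kappa)=\dim H^1(K,\kappa),\qquad h(K)=\sum_\kappa h_\kappa(K).$$
By $(*)$ and Hodge theory, $M$ is good and $h(M)=2\sum_{\alpha\neq0}k_\alpha$.

Let $K,K'$ be good. By (F3), $K*K'$ is a sum of shifts of simple modules, and by (F2) the summands with $\chi=0$ are flat. Its cohomology $H^*(K,\kappa)\otimes H^*(K',\kappa)$ lies in degrees $[-2,2]$, and in degree $0$ for almost all $\kappa$. So no shifts occur. The multiplicity of the flat summand $\kappa^{-1}$ is $\dim H^{-2}(K*K',\kappa)$.

We denote by $S^2K$ and $\Lambda^2K$ the symmetric and alternating parts of $K*K$, {\em with the flat summands removed}.

\begin{lemma}\label{rank}
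\begin{itemize}
\item[(i)] If $K$ is good, then $\rk S^2K-\rk\Lambda^2K=16\rk K+h(K)$.
\item[(ii)] $\rk\Lambda^2M=r(n-4)+h(M)/2$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The exchange of factors has $16$ fixed points on a general fibre of the sum map. By the Lefschetz formula, its trace on the generic stalk of $K*K$ is $16\rk K$. Since $H^{-1}$ has odd degree, $\kappa^{-1}$ occurs $\binom{h_\kappa}2$ times in the symmetric part and $\binom{h_\kappa+1}2$ times in the alternating part. This gives the formula.

(ii) Put $e=e(S)$. A general fibre of the sum map $S\times S\ra A$ is smooth with trivial normal bundle. Its Euler number is therefore its intersection with $c_2(S\times S)$, namely $2de+B^2$. By \eqref{dec} this equals $2e+\rk(M*M)+2cr$. Hence $\rk(M*M)=2rn+B^2$. Using Lemma \ref{irr},
\begin{align*}
\rk\Lambda^2M&=\tfrac12(2rn+B^2-16r)-\sum_{\alpha\neq0}\binom{2k_\alpha+1}2\\
&=r(n-4)+\sum_{\alpha\neq0}k_\alpha.\qedhere
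\end{align*}
\end{proof}

\subsection{The two rulings.}
Let $W\subset\overline A$ be the complement of the finite set in $(*)$. The second direct image of the universal complex, with $\Omega_S^j$ twisted by $(j-1)\Delta$, is a vector bundle of rank $e(S)$ on $W$.

The involution $\iota$ identifies the pull-back of a $\lambda$-connection with that of its dual. So this bundle carries the form
$$(u,v)\mapsto\int_S u\cup\iota^*v.$$
The form is symmetric because $\iota^2=1$, and everywhere nondegenerate by Serre duality.

Restriction to the normalization of $\Gamma_i$ maps our bundle to $p^*P_{a(\Gamma_i)}$. The transposes of these maps are the cycle classes of the contracted curves, whose intersection matrix is nondegenerate. Hence the common kernel $\sV$ is an orthogonal direct summand of rank $n$. On $W\cap A^\natural$ it is the transform of $M$.

\begin{prop}\label{factor}
We have $n\in\{3,4\}$. For $N=8$ there are good modules $M_1,M_2$, with $\chi(M_i)=2$ and supported on curves, such that
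\begin{equation}\label{conv}
M_1*M_2\cong[N]_*M\oplus\delta_0^{\,4-n}\oplus({\rm flat}).
\end{equation}
\end{prop}

\begin{proof}
{\em Step 1: factorization of the bundle.} The discriminant of $\sV$ is a $2$-torsion element of $\Pic(W)=\Pic(\hat A)\oplus\ZZ\Delta$, so it is killed by $[2]^*$. If $n=2$, then $[2]^*\sV$ is the sum of its two isotropic line bundles. This contradicts the simplicity of $[2]_*M$. So $n\geq3$.

After pull-back by $[2]$, the quadric bundle of $\sV\oplus\hol^{4-n}$ is the fibre product of two $\PP^1$-bundles, its rulings. By purity their Brauer classes come from $\Br(\overline A)[2]=\Br(\hat A)[2]$. This group is a quotient of $H^2(\hat A,\ZZ/2)$, so a second pull-back by $[2]$ kills it. After a third pull-back, every line bundle on $\hat A$ becomes a square. We obtain
$$\sW:=[N]^*(\sV\oplus\hol^{4-n})\cong\sU_1\otimes\sU_2,$$
where $\sU_i$ has rank $2$ and $\det\sU_i$ is a power of $\hol(\Delta)$. Extend $\sU_i$ to a reflexive sheaf on $\overline A$, and let $K_i$ be the inverse transform of its restriction to $A^\natural$.

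\smallskip
{\em Step 2: $K_i$ is holonomic.} The bundle $\sV_\omega$ is a summand of the Mukai transform of $Ra_*(\Omega_S^\bullet,\omega\wedge)[2]$. This complex is supported on the image of the zero set of $a^*\omega$, which has dimension $\leq1$ and is finite for almost all $\omega$. Thus $\sW_\omega$ is homogeneous for almost all $\omega$. For every $\omega$, a general twist $\sW_\omega\otimes P_x$ has no cohomology.

For almost all $\omega$, the bundles $\sU_{i,\omega}$ are slope semistable, because their tensor product is. Their second Chern classes are then nonnegative with sum zero, so they vanish. A semistable bundle with $c_1=c_2=0$ on an Abelian surface is homogeneous. So, for these $\omega$, only finitely many $x$ occur in \eqref{char}.

For the remaining $\omega$, the bundle $\sU_{i,\omega}$ still has trivial determinant and $c_2=0$. It is either homogeneous, or sits in a destabilizing sequence
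$$0\ra\sL\ra\sU_{i,\omega}\ra\sL^{-1}\otimes I\ra0.$$
Here $\sL$ has positive degree and $\sL^2$ is the colength of $I$, so $\sL$ is nef. In either case both $\sU_{1,\omega}$ and $\sU_{2,\omega}$ contain nef line bundles.

Since $\sW_\omega$ contains no ample line bundle, $\sL$ cannot be ample. Thus $\sL^2=0$ and $I=\hol$, and a general twist of $\sU_{i,\omega}$ has no cohomology. The set \eqref{char} therefore has dimension $\leq1$.

\smallskip
{\em Step 3: modulo flat modules, $K_i$ is a good module.} For almost all $\kappa$, the cohomology $H^*(K_i,\kappa)$ has dimension $2$ and lies in degree $0$. By (F2), $\mathcal H^0K_i$ has $\chi=2$, and the other cohomology modules have $\chi=0$.

Only one composition factor $M_i$ of $\mathcal H^0K_i$ has $\chi>0$. Otherwise all composition factors of $K_1*K_2$ would have $\chi\leq2$, whereas $[N]_*M$ is one of them and has $\chi=n\geq3$.

Now work modulo flat modules. Let $j\geq0$ be maximal with $\mathcal H^jK_i\neq0$, and let $Q$ be a simple quotient of this module. For almost all $\kappa$, the zero group $H^{j+1}(K_i,\kappa)$ surjects onto $H^1(Q,\kappa)$. By (F2) we get $\chi(Q)>0$, so $j=0$ and $Q=M_i$.

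Dually, there is no cohomology in negative degrees, and every simple submodule of $\mathcal H^0K_i$ is $M_i$. Since $M_i$ has multiplicity one, $K_i\cong M_i$ modulo flat modules. So $M_i$ is good, and \eqref{conv} follows from semisimplicity.

\smallskip
{\em Step 4: $\rk M_i=0$.} Fix $\kappa$ and put $h_i=h_\kappa(M_i)$. Then $\kappa^{-1}$ occurs $h_1h_2$ times in \eqref{conv}. Comparing $H^{-1}$ on the two sides,
$$h_\kappa([N]_*M)=h_1(2+2h_2)+h_2(2+2h_1)-4h_1h_2=2h_1+2h_2.$$
Summing over $\kappa$ gives
\begin{equation}\label{hsum}
N^4h(M)=2h(M_1)+2h(M_2).
\end{equation}

On $A^\natural$ we have $\det\sU_i=\hol$ and $\bigwedge^2\sW=\Sym^2\sU_1\oplus\Sym^2\sU_2$. Hence $\Lambda^2M_i=\delta_0$, and
$$[N]_*\bigl(\Lambda^2M\oplus M^{4-n}\bigr)\cong S^2M_1\oplus S^2M_2.$$
Taking ranks and applying Lemma \ref{rank},
$$\tfrac12N^4h(M)=16(\rk M_1+\rk M_2)+h(M_1)+h(M_2).$$
Together with \eqref{hsum}, this shows that $\rk M_1=\rk M_2=0$. A simple module supported at a point has $\chi=1$, so each $M_i$ is supported on a curve.
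\end{proof}

\section{The two curves, and the proof of the classification.}

Let $\nu_i:C_i\ra A$ be the normalization of the support of $M_i$. Then $M_i$ comes from a connection on an open subset of $C_i$, of rank $\rho$ say. The number $\chi(M_i)=2$ is the sum of $\rho(2g(C_i)-2)$ and of a positive integer for each singular point of the connection. So there are two possibilities:
\begin{itemize}
\item $C_i$ is an elliptic curve in $A$;
\item $C_i$ has genus $2$, and $M_i=\nu_{i*}\xi_i$ for a flat line bundle $\xi_i$ on $C_i$.
\end{itemize}
Let $\pi:C_1\times C_2\ra A$ be the sum map. It is surjective by \eqref{conv}.

\subsection{Elliptic curves do not occur.}
If $E\subset A$ is an elliptic curve, let $G_E\subset G$ be the monodromy group of $a$ over a general translate of $E$. It is a normal subgroup, because such a translate is a general fibre of $A\ra A/E$. If $G_E$ is nontrivial, it is transitive, because $G$ is $2$-transitive.

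\begin{lemma}
The curves $C_1,C_2$ are not both elliptic.
\end{lemma}

\begin{proof}
Suppose they are. Then $\pi$ is finite and \'etale, so $n=4$. Also $h(M_i)=0$, so $\ell=0$ by \eqref{hsum}. The index theorem for $K_S$ and $a^*B$ gives
$$K^2\leq B^2/d=8(d-1)/d.$$
Hence $K^2=7$, $d\geq8$ and $c=1$.

The branch curve consists of translates of $C_1$ and of $C_2$, and both kinds occur because $B^2>0$. So $G_{C_1}$ and $G_{C_2}$ are transitive. They commute, since the complement of the branch curve pulls back to a product in $C_1\times C_2$. They are therefore regular normal subgroups of a $2$-transitive group. It follows that they coincide, and are elementary Abelian of some prime exponent $p$.

In an Abelian group, the local monodromies on a punctured elliptic curve add up to zero. So a general translate of $C_1$ meets the branch curve at least twice, and the branch curve has at least two nodes.

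Over a node, the Stein factorization of $a$ has $d/p$ singular points if the two local monodromies generate the same group, and is smooth otherwise. Since $c=1$, we must have $d=p$. But then every node yields a singular point, contradicting $c=1$.
\end{proof}

\begin{lemma}
Both curves $C_1,C_2$ have genus $2$.
\end{lemma}

\begin{proof}
Suppose that $C_1$ is a translate of an elliptic curve $E$, and that $C_2$ has genus $2$. Let $\Sigma\subset C_1$ be the set of singular points of $M_1$.

The inverse image under $\pi$ of a general translate of $E$ is a union of curves $C_1\times\{y_j\}$. The sets $\Sigma+\nu_2(y_j)$ are pairwise disjoint. Otherwise a nonzero translation would preserve $\nu_2(C_2)$, and no nontrivial group acts freely on a curve of genus $2$.

Let $E'$ be a general translate of $E$, and apply this to $[N]E'$. By \eqref{conv}, each irreducible summand of $\VV|_{E'}$ is ramified only over one of the sets $\Sigma+\nu_2(y_j)$.

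Since $B^2>0$, the branch curve has a component $\Gamma$ which is not a translate of $E$. It satisfies $[N]\Gamma=s+\nu_2(C_2)$ for some $s\in\Sigma$. There are points $x,x'\in\Gamma\cap E'$ with $Nx\neq Nx'$, for otherwise $A/E$ would dominate $C_2$. These points belong to different indices $j$. So no irreducible summand of $\VV|_{E'}$ is ramified at both $x$ and $x'$.

The group $G_E$ is transitive. The normal closure in $G_E$ of the local monodromy at $x$ has orbits of equal size $\geq2$, hence at most $d/2$ orbits. So the summands ramified at $x$ have total rank $\geq d/2$. The same holds for $x'$. This contradicts $\rk\VV=d-1$.
\end{proof}

\subsection{Two curves of genus two.}
Put $\xi=\xi_1\boxtimes\xi_2$, and let $m_i$ be the degree of the isogeny $J(C_i)\ra A$. On a dense open set, \eqref{conv} reads
$$\pi_*\xi=[N]_*\VV\oplus({\rm flat}).$$

\begin{lemma}\label{sym}
The group $G$ equals $\mathfrak S_d$, and is generated by local monodromies.
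\end{lemma}

\begin{proof}
The ramification divisor of $\pi$ is the fibre product of the two Gauss maps $C_i\ra\PP^1$. These are the hyperelliptic double covers, so this divisor is reduced.

Let $z$ be a general point of a component of the branch curve of $\pi$. All ramification points over $z$ correspond to the tangent direction of that component at $z$. So two of them differ by the hyperelliptic involution on one or both factors.

Translate the $\nu_i$ so that they are odd. If $(x,y)$ were one of two distinct ramification points over $z$, we would get $2\nu_1(x)=0$, $2\nu_2(y)=0$ or $2z=0$. This fails for general $z$.

Hence the local monodromies of $\pi_*\xi$ are reflections, and those of $a$ are transpositions. A $2$-transitive group which contains a transposition contains all of them.
\end{proof}

Thus the pull-back of $\VV$ to the universal cover of $A$ still has monodromy $\mathfrak S_d$.

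If $d=2$ and $\alpha\in\hat A[2]$, twisting the double cover by $\alpha$ gives a minimal surface $S^\alpha$ with local system $\VV\otimes\alpha$. The surfaces $S$ and $S^\alpha$ have a common \'etale double cover.

\begin{lemma}\label{descent}
After replacing the $\nu_i$ by suitable lifts through $[N]$, we have $\VV\cong\pi_*\xi$ on a dense open set.
\end{lemma}

\begin{proof}
The group $\hat A[N]$ permutes the two rulings of $\sW$, and hence the two bundles $\Sym^2\sU_i$. So twisting by $\kappa\in\hat A[N]$ permutes the two modules $S^2M_i$. It therefore permutes the two loci where their $H^{-1}$ is nonzero, namely
$$Z_i=\{\gamma\in A^\natural\ |\ \nu_i^*\gamma=\xi_i^{-1}\}.$$
Each $Z_i$ is a coset of $\ker\nu_i^*$, and $h(M_i)=|Z_i|=m_i$.

Suppose that some $\kappa\in\hat A[N]$ is nontrivial on $C_1$ or on $C_2$. Then it exchanges the two modules and the two cosets. By Lemma \ref{rank}, $S^2M_i$ has positive rank. Having no flat summand, it is singular along a curve, which can only be $2\nu_i(C_i)$. So these two curves coincide.

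We may then identify $C_1$ with $C_2$ so that $\nu_1-\nu_2$ is constant. With this identification $\xi_2\xi_1^{-1}$ has order $2$. On the universal cover of $A$, the local system $\pi_*\xi$ becomes a sum of local systems of rank $2$ with local monodromies $\pm\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. These matrices commute, so $d=2$.

As $Z_1\cap Z_2=\emptyset$, there is no flat summand, and $N^4=\deg\pi=2m_1$. Now \eqref{hsum} gives $h(M)=2$. So there is a single $\alpha\neq0$ with $k_\alpha\neq0$, and it has order $2$ and $k_\alpha=1$. Then $S^\alpha$ has $p_g=q=3$ and $K^2\geq7$. By \cite{HP,Pi} such a surface is isogenous to a product. Hence so is $S$, a contradiction.

Therefore both $\nu_i$ lift through $[N]$. The local system $[N]_*\VV$ determines $\VV$ up to translation by $A[N]$. So, for suitable lifts, $\pi_*\xi=\VV\oplus({\rm flat})$.

Suppose that the flat part is nonzero, so that $\xi=\pi^*\gamma$ with $\gamma\in A^\natural$. The flat summands of $\pi_*\CC$ are the $\kappa$ with $\pi^*\kappa$ trivial. Each of them satisfies $\VV\otimes\kappa\cong\VV$, and so is trivial by Lemma \ref{sym} and Schur's lemma. Hence $\pi_*\CC=\CC\oplus(\VV\otimes\gamma^{-1})$.

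The monodromy group of $\VV\otimes\gamma^{-1}$ thus has order at most $d!$. It contains the monodromy group $\mathfrak S_d$ of $\VV$, so $\gamma$ takes values in the centre of $\mathfrak S_d$. If $d\geq3$, then $\gamma$ is trivial and $q(S)=4$. If $d=2$, then $S^\gamma\cong C_1\times C_2$. Both are impossible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
We use the lifts of Lemma \ref{descent}, and keep the notation $\nu_i,m_i,\pi$ for them. The curves $D_i=\nu_i(C_i)$ satisfy
$$D_i^2=2m_i,\qquad D_1\cdot D_2=\deg\pi=d-1.$$
By the index theorem $(d-1)^2\geq4m_1m_2$, so $d\geq3$.

By Lemmas \ref{sym} and \ref{descent}, the standard representation of $\mathfrak S_d$ is induced from a character of a subgroup of index $d-1$. There is no such subgroup for $d\geq5$. Hence $d=3$ or $d=4$.

\smallskip
{\em Case $d=3$.} Here $m_1=m_2=1$ and $D_1\equiv D_2$. So $C_1=C_2=C$ and, up to translation, $\pi$ is the sum map $C\times C\ra J(C)$. The character $\xi$ has order $3$ and is inverted by the exchange of factors. Thus $\xi=\epsilon\boxtimes\epsilon^{-1}$.

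Let $\tilde C\ra C$ be the \'etale triple cover defined by $\epsilon$. The Galois closure of $a$ is birational to the quotient of $\tilde C\times\tilde C$ by the diagonal $\ZZ/3$. So $S$ is birational to $\Sym^2(\tilde C)/(\ZZ/3)$. This surface is minimal with $K^2=7$, and we are in case (ii).

\smallskip
{\em Case $d=4$.} Here $m_1m_2\leq2$. We may assume $m_1=1$, so that $A=J(C)$ with $C=D_1$. If $m_2=2$, then $(D_2-D_1)^2=0$ and $(D_2-D_1)\cdot D_1=1$. Then $C$ would map with degree $1$ to an elliptic curve, which is absurd.

So $m_2=1$, and the Rosati invariant endomorphism $u=\phi_{D_1}^{-1}\phi_{D_2}$ satisfies $u^2-3u+1=0$. Put $\varphi=2-u$. Then $\varphi^2=\varphi+1$ and $\varphi^{-2}=u$. Hence $D_2$ is a translate of $\varphi(C)$, and up to translation $\pi(x,y)=x+\varphi(y)$.

The character $\xi$ has order $2$. The monodromy of $\pi_*\xi$ is generated by reflections $e_i\leftrightarrow\pm e_j$. So it preserves each tetrahedron, and acts on its vertices as $\mathfrak S_4$. Thus $\Nm_\pi\xi$ is trivial, and Lemma \ref{norm} gives $\xi=\eta\boxtimes\eta$. It follows that $S$ is birational, hence isomorphic, to $S(C,\varphi,\eta)$.

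The cases (i) and (iii) are disjoint by Proposition \ref{bidisk} below, whose proof does not use the theorem.
\end{proof}

\section{A new component of the moduli space, with $p_g=q=2$, $K^2=8$, $d=4$.}

The principally polarized Abelian surfaces with real multiplication by $\ZZ[\varphi]$ are parametrized by an irreducible Hilbert modular surface \cite{vdG}. The very general one is simple, and the Jacobians of smooth curves form a dense Zariski open subset. The monodromy acts on $A[2]\cong\mathbb F_4^2$ as $SL_2(\mathbb F_4)$, hence transitively on the choices of $\eta$. So the triples $(C,\varphi,\eta)$ form an irreducible family of dimension $2$. By \eqref{local}, the construction of $S$ works in families.

\begin{prop}\label{bidisk}
The universal cover of a golden surface is not the bidisk. In particular, a golden surface is not isogenous to a product.
\end{prop}

\begin{proof}
Compact quotients of the bidisk by irreducible lattices have $q=0$ \cite{MS}. So it suffices to show that $S$ is not isogenous to a product. This property is invariant under deformation, so we may assume that $A$ is simple.

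An irregular surface isogenous to a product of unmixed type has an irrational pencil. This is impossible here, since $a$ is surjective and $A$ is simple. In the mixed case, $S$ maps onto the symmetric square of a curve of genus $q=2$ \cite{Ca} (see also \cite[\S2.1]{PRR}). Then $a$ would contract a curve, whereas $a$ is finite.
\end{proof}

\begin{prop}\label{open}
For every golden surface $h^1(T_S)=2$, and all small deformations of $S$ are golden.
\end{prop}

\begin{proof}
Let $\sN_a=a^*T_A/T_S$ and $\sN_\pi=\pi^*T_A/T_{C\times C}$ be the normal sheaves. They are quotients of the restrictions of $T_A$ to the ramification schemes.

Near a ramification point, two identifications \eqref{local} agree, or differ by the involution of a local double cover. Such an involution is the identity on the ramification scheme. So the identifications glue to an isomorphism $a_*\sN_a\cong\pi_*\sN_\pi$, compatible with the maps from $T_A$.

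The map $H^1(T_{C\times C})\ra H^1(\pi^*T_A)$ is injective, by the K\"unneth formula and the infinitesimal Torelli theorem in genus $2$. Hence $H^0(T_A)$ surjects onto $H^0(\sN_\pi)=H^0(\sN_a)$. Since $q(S)=2$, we have $H^1(a^*T_A)=H^1(T_A)$, and therefore
$$H^1(T_S)=\ker\bigl(H^1(T_A)\ra H^1(\sN_a)\bigr)=\ker\bigl(H^1(T_A)\ra H^1(\sN_\pi)\bigr).$$

An element of the last kernel is a first order deformation of $A$ along which $\pi$ deforms. Deformations of $C\times C$ are products, so such an element preserves the classes of $C$ and $\varphi(C)$. These classes are independent, and the pairing $H^1(T_A)\times H^{1,1}(A)\ra H^2(\hol_A)$ is perfect. So $h^1(T_S)\leq2$.

On the other hand, the Kodaira--Spencer map of our two-dimensional family is injective, because its composition with $H^1(T_S)\ra H^1(T_A)$ is. Our family is therefore the Kuranishi family of $S$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
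The assertions on a single surface are Propositions \ref{golden} and \ref{bidisk}. By Proposition \ref{open}, the golden surfaces form an irreducible open subset of dimension $2$ of the moduli space.

The symmetric surfaces form a closed subset. Indeed, the automorphism scheme of a family of canonical models is finite over the base, and the action of an automorphism on $H^1$ is locally constant. By Theorem \ref{main1}, the golden surfaces are exactly the symmetric surfaces with $K^2=8$ which are not isogenous to a product. Hence they also form a closed subset.
\end{proof}

\end{document}
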